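\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\operatorname{av}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
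\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\numberwithin{equation}{section}

\title{Fusion, energy, and bounds on symmetry\\ in chiral conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that only finitely many non-abelian finite simple groups act faithfully on conformal nets whose central charge lies below a given bound. Neither rationality nor finite generation is assumed. This follows from a bound, in terms of the central charge alone, on the multiplicity of a lightest charged sector of an arbitrary conformal subnet. The same bound limits the number of lightest primary fields of a net, however large their weight. We also show that an irreducible representation $\pi$ of large lowest weight has finite Jones index, at most exponential in the central charge, provided that $\pi\boxtimes\bar\pi$ contains nothing lighter than $\pi$ apart from the vacuum. The main tool is an energy inequality for the positive cone of a Connes fusion product.
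\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A conformal net encodes a unitary chiral conformal field theory in a family of von Neumann algebras attached to the intervals of the circle. Its first invariant is the central charge $c$, which is commonly read as the number of degrees of freedom. A basic problem is to decide how much of the theory this number controls. For $c<1$ there is a classification \cite{KL04}. Beyond that range, a single value of $c$ can carry infinitely many rational nets, with unbounded global index and with generating fields of unbounded weight.

Symmetry groups are a natural test. Every finite group acts on some conformal net, by permuting the factors of a tensor power, but this construction makes the central charge large. We show that for simple groups the cost cannot be avoided.

\begin{thmalpha}\label{thm:A}
For every $c>0$ there is a number $K(c)$ with the following property. Let $G\ne1$ be a compact group of automorphisms of a conformal net of central charge at most $c$. Consider the lowest eigenspace of $L_0$ on which $G$ acts non-trivially. Then every irreducible representation of $G$ in this eigenspace has dimension at most $K(c)$.

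Consequently, only finitely many non-abelian simple groups occur as composition factors of finite groups of automorphisms of conformal nets of central charge at most $c$.
\end{thmalpha}

The difficulty is that the eigenspace in question can have arbitrarily high energy at fixed $c$, as it does for lattice nets of large radius. Bounds on the number of states at a given energy therefore do not suffice.

Theorem \ref{thm:A} is a special case of a statement about subnets. Let $\cB\subsetneq\cA$ be a conformal subnet, with vacuum Hilbert spaces $\cH_\cB\subset\cH$. We call the least eigenvalue of $L_0$ on $\cH\ominus\cH_\cB$ the \emph{gap} of the inclusion.

\begin{thmalpha}\label{thm:B}
Let $\cB\subsetneq\cA$ be a conformal subnet with central charge at most $c$ and gap $h$. Every irreducible representation of $\cB$ of lowest weight $h$ occurs in $\cH\ominus\cH_\cB$ with multiplicity at most $K(c)$. Moreover, there is an absolute constant $C_0$ such that the multiplicity is at most $e^{C_0(c+1)}$ when $h\ge C_0(c+1)$.
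\end{thmalpha}

The index of the subnet may be infinite. For the Virasoro subnet we get an analogue of the bound on the kissing number of a lattice in terms of its rank.

\begin{coralpha}\label{cor:C}
In a conformal net of central charge at most $c$, the Virasoro primary vectors of least positive weight span a space of dimension at most $K(c)$.
\end{coralpha}

The same method bounds the index of Jones--Wassermann subfactors.

\begin{thmalpha}\label{thm:D}
Let $\pi$ be an irreducible representation of a conformal net of central charge $c$, with lowest weight $h\ge C_0(c+1)$. Suppose that $L_0\ge h$ on the orthogonal complement of the vacuum subrepresentations of $\pi\boxtimes\bar\pi$. Then $\pi$ has finite index, and its statistical dimension is at most $e^{C_0(c+1)}$.
\end{thmalpha}

Our starting point is Tener's article \cite{Ten24}, which uses the positivity built into Connes fusion to prove that Jones--Wassermann subfactors have finite index. The comparison of nets with vertex operator algebras pursued there has since advanced considerably \cite{HT25,OAI26,WY26}. Those results concern one theory at a time, whereas we ask for bounds valid for all theories of a given central charge.

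The closest results of that kind known to us come from the conformal bootstrap. They bound degeneracies at low energy \cite{HSC11}, or the weight of the lightest charged field for a $U(1)$ symmetry or an anomalous symmetry \cite{BDFK16,LS19}. Anomalies of finite symmetries also give lower bounds on $c$ \cite{Anom26}. The bootstrap bounds rely on a modular invariant partition function, and the vacuum character of a general conformal net is not one. Henriques and Tener proved that the eigenspaces of $L_0$ are always finite-dimensional \cite{HT26}. We need a uniform version of this as an auxiliary step.

Our results have two limitations. First, Theorem \ref{thm:A} falls short of the analogue of Jordan's theorem, which would provide an abelian subgroup of bounded index; we leave that open. Second, the constant $K(c)$ is made explicit only in the range $h\ge C_0(c+1)$.

\subsubsection*{Energy and the positive cone of a fusion product}

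A vector $\Psi$ in a representation $\pi$ can be cut along a diameter of the circle, and each half can be doubled by reflection. This produces positive vectors $\Psi^+$ in $\pi\boxtimes\bar\pi$ and $\Psi^-$ in the vacuum representation. We show in Theorem \ref{thm:energy} that the sum of their energies is at most twice the energy of $\Psi$. The proof combines the non-commutative Beurling--Deny argument \cite{Cip97} with the known relation between translations and modular operators (see \cite{BDL07}). Energies of purifications also play a central part in the work of Ceyhan and Faulkner \cite{CF20}.

\subsubsection*{Heavy sectors}

Suppose that $h$ is much larger than $c$. If we double slightly less than half of a suitable vector of energy about $h$, the result has energy below $h$. By hypothesis it is then nearly neutral. So the charge is invisible from each of two intervals which together cover all of the circle except for an arc of length comparable to $\sqrt{c/h}$. Moving a cut across this arc has an energy cost controlled by $c$, and this bounds the dimension of the charge. The argument is modelled on the bound for the size of shares in quantum secret sharing \cite{Got00}. Its last step is close in spirit to Longo's relation between index and modular energy \cite{Lon97}.

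\subsubsection*{Structure of the article}

Section \ref{sec:background} collects background. Section \ref{sec:energy} proves the energy inequality and constructs the vector to which we apply it. Section \ref{sec:bounds} proves Theorems \ref{thm:B} and \ref{thm:D}. Section \ref{sec:applications} deduces Theorem \ref{thm:A} and Corollary \ref{cor:C}, and discusses what remains open.

\section{Background}\label{sec:background}

\subsection{Conformal nets and the stress-energy tensor}

Conformal nets are local, diffeomorphism covariant, and have a unique vacuum $\Omega\in\cH$. We refer to \cite[\S3]{CKLW18} for the axioms and for Haag duality, factoriality, and the Reeh--Schlieder and Bisognano--Wichmann theorems. The split property is automatic \cite{MTW18}. Hilbert spaces are separable, and inner products are linear in the second variable. We write $\omega_\xi=\ip{\xi,\,\cdot\,\xi}$ and $\omega=\omega_\Omega$.

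We identify $S^1$ with $\bbR/2\pi\bbZ$ and put $I_+=(0,\pi)$ and $I_-=(-\pi,0)$. Functions on $S^1$ are real and smooth. We set $\check f(\theta)=f(-\theta)$, and write $\av(f)=\hat f_0$ for the mean. The norms $\norm{f}_p$ refer to $d\theta/2\pi$. We will use
\begin{equation}\label{eq:half}
|f|_{1/2}^2:=\sum_{n>0}n|\hat f_n|^2\le\norm{f}_2\norm{f'}_2 .
\end{equation}

Every representation $\pi$ of a conformal net is covariant under a positive energy representation $U_\pi$ of the Virasoro group \cite{Wei06,Hen19}, which is a direct integral of irreducible ones \cite{NS15}. We write $L(c,h)$ for the Hilbert space of the irreducible representation of lowest weight $h$. The flow of $f\partial_\theta$ has self-adjoint generator $T_\pi(f)=\sum\hat f_nL_n$. One has $T_\pi(1)=L_0$, and $e^{iT_\pi(f)}=\pi_I(e^{iT(f)})$ when $\supp f\subset I$. We often omit the subscript $\pi$.

By the linear energy bounds \cite{GW85}, $T(f)$ is $L_0$-bounded and has $\Dom(L_0)$ as a core. It therefore defines a continuous form $\sT_f(\xi,\eta)$ on $\Dom(L_0^{1/2})$, linear in $f$, which equals $\ip{T(f)\xi,\eta}$ whenever $\xi$ also lies in $\Dom(T(f))$. Put $\sT_f[\xi]=\sT_f(\xi,\xi)$.

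For $f\ge0$, the Fewster--Hollands inequality \cite{FH05} gives $T(f)\ge-\frac{c}{24}\av(f'^2/f)$. Since $f'^2\le2\norm{f''}_\infty f$, we obtain
\begin{equation}\label{eq:QEI}
\sT_f[\xi]\ \ge\ -c\,\norm{f''}_\infty\,|\supp f'|\,\norm{\xi}^2\qquad(f\ge0).
\end{equation}

For a M\"obius transformation $m$ we have $U(m)T(f)U(m)^*=T(m_*f)$, where $m_*f=(m'f)\circ m^{-1}$. The modular conjugation $J$ of $(\cA(I_+),\Omega)$ implements the reflection $\theta\mapsto-\theta$, and $JT(f)J=T(\check f)$.

\subsection{Standard forms and fusion with the conjugate}\label{sec:standard}

Let $M$ be a von Neumann algebra with a cyclic and separating vector $\Omega$, and let $\cP$ be the closure of $\Delta^{1/4}M_+\Omega$. We use the following facts from \cite{Ara74,Haa75}.
\begin{itemize}
\item The cone $\cP$ is self-dual, is fixed pointwise by $J$, and is the same for $M$ and $M'$. It is invariant under $xJxJ$ for $x\in M$. Every automorphism of $M$ is implemented by a unique unitary preserving $\cP$, and this unitary commutes with $J$.
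\item Every normal positive functional is $\omega_\xi$ for a unique $\xi\in\cP$, and
\begin{equation}\label{eq:araki}
\norm{\xi-\eta}^2\le\norm{\omega_\xi-\omega_\eta}\qquad(\xi,\eta\in\cP).
\end{equation}
\item Every $J$-fixed vector is $\Phi=\Phi_+-\Phi_-$ with $\Phi_\pm\in\cP$ orthogonal. The vector $|\Phi|=\Phi_++\Phi_-$ induces the same functional on $M$ as $\Phi$.
\item The standard form of $M_n(\bbC)\otimes M$ is the space of matrices $(\xi_{ij})$ with entries in $\cH$. Its modular conjugation is $(\xi_{ij})\mapsto(J\xi_{ji})$, and $\Delta$ acts entrywise.
\end{itemize}

Let $\pi$ be a representation of $\cA$, and fix an interval $I_0$ whose closure lies in $I_+$. Up to unitary equivalence, $\pi$ is a representation $\rho$ on $\cH$ which is the identity on $\cA(I_0')$. Haag duality gives $\rho(\cA(I_+))\subset\cA(I_+)$. The conjugate representation is $\bar\rho=J\rho(J\,\cdot\,J)J$, localized in $-I_0$ \cite{GL96}. The fusion product $\pi\boxtimes\bar\pi$ is the representation $\rho\bar\rho$ on $\cH$. It agrees with $\rho$ on intervals disjoint from $-I_0$, and with $\bar\rho$ on intervals disjoint from $I_0$.

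\begin{Definition}
Let $\Psi$ be a vector in the representation $\rho$, and let $\cP$ be the cone of $\cA(I_+)$. We denote by $\Psi^\pm\in\cP$ the vector which induces the same functional as $\Psi$ on $\cA(I_\pm)$. We regard $\Psi^+$ as a vector in $\pi\boxtimes\bar\pi$, and $\Psi^-$ as a vector in the vacuum representation.
\end{Definition}

\begin{Remark}\label{rem:matrix}
Suppose that $\cH_\pi=\bbC^d\otimes\cH$ is a sum of copies of the vacuum. We may take $\rho=\sum s_i(\,\cdot\,)s_i^*$, with isometries $s_i\in\cA(I_0)$ such that $\sum s_is_i^*=1$. The unitary $(\xi_{ij})\mapsto\sum s_iJs_jJ\xi_{ij}$ identifies $d^2$ copies of the vacuum with $\rho\bar\rho$. It identifies $\Psi^+$ with the positive vector which represents the state of $\Psi$ on $M_d(\bbC)\otimes\cA(I_+)$.
\end{Remark}

\subsection{Subnets and multiplets}

A \emph{conformal subnet} $\cB\subset\cA$ is a M\"obius covariant subnet which contains the Virasoro subnet $\cV$. Let $e_\cB$ be the projection onto $\cH_\cB=\overline{\cB(I)\Omega}$. By the theorems of Bisognano--Wichmann and Takesaki, there are conditional expectations $E:\cA(I)\to\cB(I)$ with $e_\cB xe_\cB=E(x)e_\cB$.

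\begin{Definition}
Let $\cB\subsetneq\cA$ have gap $h$. A \emph{multiplet} of size $d$ is an orthonormal family $W_1,\dots,W_d\in\cH\ominus\cH_\cB$ with $L_0W_i=hW_i$ and
\begin{equation}\label{eq:multiplet}
\ip{W_i,xW_j}=\delta_{ij}\ip{W_1,xW_1}\qquad\text{for all }x\in\textstyle\bigvee_I\cB(I).
\end{equation}
\end{Definition}

If an irreducible representation of $\cB$ of lowest weight $h$ occurs at least $d$ times in $\cH\ominus\cH_\cB$, then copies of one lowest weight vector form a multiplet of size $d$. The members of a multiplet are Virasoro primary, because $\cH\ominus\cH_\cB$ is invariant under the $L_n$ and has no vectors of lower energy.

\section{Positive vectors in fusion products}\label{sec:energy}

\subsection{The energy inequality}

\begin{Lemma}\label{lem:pos}
Let $g=\check g\ge0$ and $t\ge0$. Then $e^{-tT(g)}$, acting entrywise, preserves the cone of $M=M_n(\bbC)\otimes\cA(I_+)$.
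\end{Lemma}

\begin{proof}
Write $\Omega$ also for the matrix $1\otimes\Omega$. The positive operator $Q=T(1+\cos\theta)$ generates translations, and $x_t:=e^{itQ}xe^{-itQ}\in M$ for $x\in M$ and $t\ge0$. The Bisognano--Wichmann theorem gives
\[
\Delta^{is}x_t\Omega=\exp(ie^{-2\pi s}tQ)\,\Delta^{is}x\Omega\qquad(s\in\bbR).
\]
Both sides extend holomorphically to $-\frac12<\operatorname{Im}s<0$. At $s=-i/4$ we find $e^{-tQ}\Delta^{1/4}x\Omega=\Delta^{1/4}x_t\Omega$, so $e^{-tQ}$ preserves the cone. The same argument for $M'$ applies to $T(1-\cos\theta)$. By the Trotter formula, $e^{-tL_0}$ preserves the cone.

Now let $g=\check g>0$. There is a diffeomorphism $\gamma$ commuting with the reflection and preserving $I_+$ such that $T(g)=aU(\gamma)L_0U(\gamma)^*+b$, with $a>0$ and $b\in\bbR$. Let $u$ be the cone-preserving unitary which implements the same automorphism of $\cA(I_+)$ as $U(\gamma)$. Then $u^*U(\gamma)\in\cA(I_-)$. It commutes with $J$ up to a phase, so it also lies in $\cA(I_+)$ and is a scalar. Hence $e^{-tT(g)}=e^{-tb}ue^{-taL_0}u^*$ preserves the cone of $M$.

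For general $g$, the operators $T(g+\delta)$ are uniformly bounded below and converge to $T(g)$ on a common core as $\delta\downarrow0$. Their semigroups therefore converge strongly.
\end{proof}

\begin{Theorem}\label{thm:energy}
Let $\pi$ be any representation of a conformal net, and let $\Psi\in\cH_\pi$ lie in $\Dom(L_0^{1/2})$. Then $\Psi^\pm\in\Dom(L_0^{1/2})$ and
\[
\sT_1[\Psi^+]+\sT_1[\Psi^-]\le2\,\sT_1[\Psi].
\]
\end{Theorem}

\begin{proof}
Let $M=M_2(\bbC)\otimes\cA(I_+)$, with modular conjugation $J_M$. Let the net act on the four entries of the standard form by
\[
\Pi=\begin{pmatrix}\mathrm{id}&\bar\rho\\ \rho&\rho\bar\rho\end{pmatrix}.
\]
Write $1=f+\check f+g$ with $f,g\ge0$, where $f$ is supported in $I_+$ and equals $1$ near the closure of $I_0$. Then $T_\Pi(g)$ is $T(g)$ acting entrywise. The operator $x=e^{-tT_\Pi(f)}$ is the element $\operatorname{diag}(e^{-tT(f)},e^{-tT_\rho(f)})$ of $M$, and $e^{-tT_\Pi(\check f)}=J_MxJ_M$. By Lemma \ref{lem:pos} and the Trotter formula, $S_t=e^{-tT_\Pi(1)}$ preserves the cone of $M$.

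Consider the $J_M$-fixed vector $\Phi$ below. Its absolute value is as indicated, because the diagonal matrix is positive and induces the same functional on $M$:
\[
\Phi=\begin{pmatrix}0&J\Psi\\ \Psi&0\end{pmatrix},\qquad
|\Phi|=\begin{pmatrix}\Psi^-&0\\0&\Psi^+\end{pmatrix}.
\]
The two vectors have the same norm, and
\[
\ip{|\Phi|,S_t|\Phi|}-\ip{\Phi,S_t\Phi}=4\ip{\Phi_+,S_t\Phi_-}\ge0.
\]
So the expectation of $(1-S_t)/t$ is no larger in $|\Phi|$ than in $\Phi$. Let $t\downarrow0$, and note that $J\Psi$ has the same energy in $\bar\rho$ as $\Psi$ has in $\rho$.
\end{proof}

\subsection{Concentration of energy}

We will need control of the whole energy distribution of $\Psi^+$. Fix once and for all a smooth even function $\beta:\bbR\to[0,1]$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. The letter $C$ denotes constants which depend only on $\beta$. For $0<\eps<1/10$, let $g$ be the sum of the bumps $\beta(\theta/\eps)$ at $0$ and $\beta((\theta-\pi)/\eps)$ at $\pi$. Put
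\[
g_t=g(\,\cdot\,+t),\qquad f_\pm=(1-g)1_{I_\pm}.
\]

\begin{Lemma}\label{lem:conc}
Let $\Psi\in\cH_\pi$ be a unit vector in $\Dom(L_0)$. Suppose that $h_+\in\bbR$ and $B\ge c/\eps$ satisfy
\[
\norm{(T(f_+)-h_+)\Psi}\le B,\qquad \sT_{g_t}[\Psi]\le B\quad(|t|\le\eps).
\]
Then for $\Lambda\ge2/\eps$, the spectral measure of $L_0$ in the vector $\Psi^+$ gives mass at most $CB/\Lambda$ to the set $\{x:|x-2h_+|\ge\Lambda\}$.
\end{Lemma}

\begin{proof}
If $k$ is supported in $I_\pm$, then $T(k)$ has the same spectral measure in $\Psi^\pm$ as in $\Psi$. Since $J\Psi^\pm=\Psi^\pm$, this is also the spectral measure of $T(\check k)$ in $\Psi^\pm$. In particular
\begin{equation}\label{eq:bulk}
\norm{(T(f_\pm)-h_+)\Psi^+}\le B.
\end{equation}
It also follows that $\sT_k[\Psi^+]+\sT_k[\Psi^-]=\sT_{k+\check k}[\Psi]$ whenever $k$ vanishes near $0$ and $\pi$. Take $k=1-g_t$ with $|t|\le\eps$, and subtract this identity from the inequality of Theorem \ref{thm:energy}. We get
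\[
\sT_{g_t}[\Psi^+]+\sT_{g_t}[\Psi^-]\le\sT_{g_t+g_{-t}}[\Psi]\le2B.
\]
By \eqref{eq:QEI}, the forms $\sT_{g_t}+\kappa$ are positive for some $0\le\kappa\le Cc/\eps\le CB$. Hence
\begin{equation}\label{eq:edge}
\sT_{g_t}[\Psi^+]+\kappa\le CB\qquad(|t|\le\eps).
\end{equation}

Put $\xi_t=e^{it(L_0-2h_+)}\Psi^+$ and $\varphi(t)=\ip{\xi_0,\xi_t}$. Since $1=f_++f_-+g$,
\[
-i\varphi'(t)=\sum_\pm\ip{(T(f_\pm)-h_+)\xi_0,\xi_t}+\sT_g(\xi_0,\xi_t).
\]
We bound the sum by \eqref{eq:bulk}. For the last term we use the Cauchy--Schwarz inequality for $\sT_g+\kappa$, together with $\sT_g[\xi_t]=\sT_{g_t}[\xi_0]$ and \eqref{eq:edge}. This gives $|\varphi'(t)|\le CB$ for $|t|\le\eps$. With $\tau=2/\Lambda\le\eps$, the truncation inequality for characteristic functions bounds the mass in question by
\[
\tau^{-1}\int_{-\tau}^{\tau}(1-\varphi(t))\,dt\le CB\tau. \qedhere
\]
\end{proof}

\subsection{A squeezed Virasoro vector}

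For the rest of this section $h\ge c>1$, and
\[
\eps=\sqrt{c/h},\qquad u=\sqrt{ch}=h\eps=c/\eps.
\]
In a primary vector of weight $h$, the standard deviation of $T(f_+)$ contains a term of order $\sqrt{h\log(1/\eps)}$. For bounds uniform in $h$ we must remove the logarithm, which we do by squeezing one mode. Set
\[
\norm{f}_{[\eps]}=\norm{f}_\infty+\norm{f'}_1+\eps\norm{f'}_\infty+\eps^{3/2}\norm{f''}_2.
\]

\begin{Lemma}\label{lem:squeeze}
For every $A\ge1$ there is a constant $C_A$, independent of $c$ and $h$, with the following property. If $\norm{w}_{[\eps]}\le A$, there is a unit vector $v\in L(c,h)$ in $\Dom(L_0)$ such that
\[
\norm{(T(f)-h\av(f))v}\le C_A\,u\,(1+|f-\nu w|_{1/2})
\]
for all $\nu\in\{0,\pm1\}$ and all $f$ with $\norm{f}_{[\eps]}\le A$.
\end{Lemma}

\begin{proof}
We use Fairlie's oscillator representation \cite[\S3.4]{KR87}. Let $\cF$ be the Fock space, with vacuum $v_0$, of operators $a_n=a_{-n}^*$ satisfying $[a_m,a_n]=m\delta_{m,-n}$ and $a_0=0$. Put $a(k)=\sum\hat k_na_n$, and let $T^0$ be the free stress-energy tensor. Choose $\lambda,\mu>0$ with $c=1+12\lambda^2$ and $2h=\lambda^2+\mu^2$. Then
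\begin{equation}\label{eq:fairlie}
T(f)=h\av(f)+\mu\,a(f)+\lambda\,a(f')+T^0(f)
\end{equation}
is a unitary Virasoro representation of central charge $c$. Its character is that of the Verma module, which is irreducible for $c>1$ and $h>0$. So $\cF=L(c,h)$.

Let $X=a(w)$ and $\chi(x)=e^{-x^2/4}$. Define $Z=\norm{\chi(X)v_0}$ and $v=Z^{-1}\chi(X)v_0$. We claim that every vector $\eta$ with at most two particles satisfies
\begin{equation}\label{eq:twoparticle}
\norm{\chi^{(j)}(X)\eta}\le CZ\norm{\eta}\qquad(j=0,1,2).
\end{equation}
To see this, write $\cF=L^2(\bbR,\text{Gaussian})\otimes\cF'$, so that $X$ is multiplication by $\sigma x$ with $\sigma=|w|_{1/2}$. Then $\eta=\sum_{k\le2}H_k(x)\otimes\eta_k$, where the $H_k$ are the normalized Hermite polynomials. The functions $\chi^{(j)}/\chi$ are fixed polynomials. After reweighting the Gaussian measure by $Z^{-2}\chi(\sigma x)^2$, both $x$ and $\sigma x$ are centred Gaussians of variance at most $1$. This proves \eqref{eq:twoparticle}, and also $\norm{Xv}\le1$.

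Conjugation by $e^{-isX}$ sends $a(k)$ to $a(k)-s\av(kw')$, and sends $T^0(f)$ to $T^0(f)-s\,a(fw')+\frac12s^2\av(fw'^2)$. Fourier inversion gives
\begin{align*}
a(k)\chi(X)v_0&=\chi(X)a(k)v_0+i\av(kw')\chi'(X)v_0,\\
T^0(f)\chi(X)v_0&=\chi(X)T^0(f)v_0+i\chi'(X)a(fw')v_0-\tfrac12\av(fw'^2)\chi''(X)v_0.
\end{align*}
The case $f=1$ shows that $v\in\Dom(L_0)$. We have $\norm{a(k)v_0}=|k|_{1/2}$ and $\norm{T^0(f)v_0}\le|f'|_{1/2}$. So \eqref{eq:twoparticle} yields
\begin{align*}
\norm{a(k)v}&\le C\big(|k|_{1/2}+|\av(kw')|\big),\\
\norm{T^0(f)v}&\le C\big(|f'|_{1/2}+|fw'|_{1/2}+|\av(fw'^2)|\big).
\end{align*}
Our hypotheses give $\norm{f'}_2,\norm{w'}_2\le A\eps^{-1/2}$. By \eqref{eq:half}, each of $|f'|_{1/2}$, $|fw'|_{1/2}$, $|\av(f'w')|$ and $|\av(fw'^2)|$ is at most $C_A/\eps$. Since $\lambda\le c$, the last two terms of \eqref{eq:fairlie} contribute at most $C_Au$. Finally $\mu\le2u$, and
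\[
\norm{a(f)v}\le\norm{Xv}+\norm{a(f-\nu w)v}\le C_A(1+|f-\nu w|_{1/2}).\qedhere
\]
\end{proof}

\begin{Proposition}\label{prop:vector}
For every $\delta\in(0,1)$ there is a constant $C_\delta\ge1$ with the following property. Let $c>1$ and $h\ge C_\delta c$. Then there are a number $\alpha\in(0,1/10)$, M\"obius transformations $m_1,m_2$ with
\[
m_1I_+=(\alpha,\pi),\qquad m_2I_+=(-\pi,-\alpha),
\]
a number $\kappa$, and a unit vector $v\in L(c,h)$ in $\Dom(L_0)$, such that the following holds. For any representation $\pi$ of a net of central charge $c$, and any isometric Virasoro intertwiner $\iota:L(c,h)\to\cH_\pi$, the vector $\psi=\iota v$ satisfies:
\begin{enumerate}
\item For $j=1,2$ and $\Psi_j=U_\pi(m_j)^*\psi$, we have $\norm{1_{[h,\infty)}(L_0)\Psi_j^+}\le\delta$.
\item With $p(\theta)=\beta(\theta/\alpha)$, the operator $P=T_\pi(p)+\kappa$ is positive, and $\alpha\ip{\psi,P\psi}\le C_\delta c$.
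\end{enumerate}
\end{Proposition}

\begin{proof}
Put $\alpha=\ell\eps$, where $\ell\ge4$ will be chosen in terms of $\delta$. By taking $C_\delta$ large we can then make $\alpha$ smaller than any given absolute constant. Define $m_1$ by
\[
\tan(m_1(\theta)/2)=\tan(\theta/2)+\tan(\alpha/2),
\]
and put $m_2(\theta)=-m_1(\pi-\theta)$. Let $F_j=(m_j)_*f_+$, so that $F_2=\check F_1$. Let $w=(F_1-F_2)/2$.

The maps $m_j$ stay in a compact family. Hence $F_j$, $w$, $(m_j)_*g_t$ and $p$ all satisfy $\norm{\,\cdot\,}_{[\eps]}\le C$, with $C$ independent of $\ell$. Let $v$ be the vector given by Lemma \ref{lem:squeeze} for $w$.

The function $1-F_1-F_2$ is bounded, and is $O(\alpha)$ outside a set of measure $O(\alpha)$. By \eqref{eq:half},
\[
|F_1-w|_{1/2}=|F_2+w|_{1/2}=\tfrac12|1-F_1-F_2|_{1/2}\le C(\alpha^{1/2}\eps^{-1/2})^{1/2}=C\ell^{1/4}.
\]
Similarly $|(m_j)_*g_t|_{1/2}\le C$ and $h\av((m_j)_*g_t)\le Ch\eps=Cu$. So both $\Psi_j$ satisfy the hypotheses of Lemma \ref{lem:conc}, with $B=C\ell^{1/4}u$ and $h_+=h\av(F_1)$.

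Since $m_1'(\theta)=1-\frac\alpha2\sin\theta+O(\alpha^2)$, for small $\alpha$ we have
\[
2h_+\le\frac h\pi\int_0^\pi m_1'(\theta)^2\,d\theta=h\Big(1-\frac{2\alpha}\pi+O(\alpha^2)\Big)\le h-\frac{\ell u}2.
\]
Apply Lemma \ref{lem:conc} with $\Lambda=\ell u/2\ge2/\eps$. It gives $\norm{1_{[h,\infty)}(L_0)\Psi_j^+}^2\le C\ell^{-3/4}$. We choose $\ell$ to make this at most $\delta^2$, which proves (1).

By \eqref{eq:QEI}, $P$ is positive for $\kappa=Cc/\alpha$. Since $|p|_{1/2}\le C$, Lemma \ref{lem:squeeze} gives $\ip{\psi,P\psi}\le C(h\alpha+u)\le C\ell u$. Thus $\alpha\ip{\psi,P\psi}\le C\ell^2c$, which proves (2).
\end{proof}

\section{Bounds on index and multiplicity}\label{sec:bounds}

We begin with a reduction. If $\cA$ has central charge $c'\le c$, we may tensor $\cA$, its subnets and its representations with the Virasoro net of central charge $c+1-c'\ge1$ in its vacuum representation. This preserves gaps, multiplets, indices and the hypothesis of Theorem \ref{thm:D}. It therefore suffices to treat nets of a \emph{fixed central charge $c>1$}, and to prove the estimates with $c$ in place of $c+1$. We do so throughout this section.

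\subsection{Heavy sectors}

Fix $\delta=1/200$, assume $h\ge C_\delta c$, and keep the notation of Proposition \ref{prop:vector}. Put $I=(\alpha,\pi)$. Let $I_s$ be the image of $(-\alpha,\pi)$ under the flow of $p\partial_\theta$ at time $s$. Since $p\ge0$, $p=1$ on $[-\alpha,\alpha]$, and $p=0$ near $\pi$, we have
\begin{equation}\label{eq:flow}
I_s\subset I\qquad(s\ge2\alpha).
\end{equation}

\begin{Lemma}\label{lem:hardy}
Let $\psi_1,\psi_2$ be vectors of norm at most $1$ within distance $1/8$ of $\psi$. Suppose that $|\ip{\psi_1,e^{isP}\psi_2}|\le1/d$ for all $s\ge2\alpha$. Then $d\le e^{C_0c}$, where $C_0\ge C_\delta$ is an absolute constant.
\end{Lemma}

\begin{proof}
The function $F(z)=\ip{\psi_1,e^{izP}\psi_2}$ is holomorphic and bounded by $1$ in the upper half-plane, and is continuous up to the boundary. For $\tau=\alpha/(4C_\delta c)$,
\[
|F(i\tau)|\ge\ip{\psi,e^{-\tau P}\psi}-\tfrac14\ge1-\tau\ip{\psi,P\psi}-\tfrac14\ge\tfrac12.
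\]
The harmonic measure of $[2\alpha,\infty)$ seen from $i\tau$ is $\pi^{-1}\arctan(\tau/2\alpha)$. Since $\log|F|$ is subharmonic,
\[
\frac{\log d}{\pi}\arctan\frac1{8C_\delta c}\le\log2.\qedhere
\]
\end{proof}

\begin{Theorem}\label{thm:heavy}
If $\cB\subsetneq\cA$ has gap $h\ge C_0c$, then every multiplet has size $d\le e^{C_0c}$.
\end{Theorem}

\begin{proof}
Let $\iota_i:L(c,h)\to\cH$ be the isometric intertwiner sending a fixed lowest weight unit vector to $W_i$. We apply Proposition \ref{prop:vector} to $\cH_\pi=\bbC^d\otimes\cH$ and $\iota=d^{-1/2}(\iota_1,\dots,\iota_d)$.

Let $\Psi$ be $\Psi_1$ or $\Psi_2$, and view $\xi=\Psi^+$ as a matrix as in Remark \ref{rem:matrix}. The Virasoro group acts through $\bigvee\cB(I)$. So by \eqref{eq:multiplet}, the state of $\Psi$ on $M_d(\bbC)\otimes\cB(I_+)$ is a product $\tr\otimes\varphi$, where $\tr$ is the normalized trace. All vectors of energy below $h$ lie in $\cH_\cB$, and so $\norm{(1-e_\cB)\xi}\le\delta$. For $x$ in the unit ball of $M_d(\bbC)\otimes\cA(I_+)$ we therefore have
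\[
|\omega_\xi(x)-\omega_{e_\cB\xi}(x)|\le2\delta,\qquad
|\omega_{e_\cB\xi}(x)-\omega_\xi((\mathrm{id}\otimes E)x)|\le\delta^2.
\]
Thus $\norm{\omega_\xi-\tr\otimes(\varphi\circ E)}\le3\delta$. Let $\zeta\in\cP$ represent $\varphi\circ E$. By \eqref{eq:araki},
\[
\norm{\xi-d^{-1/2}\,1\otimes\zeta}\le\sqrt{3\delta}<1/8.
\]

The map $x\xi\mapsto x\Psi$ extends to a partial isometry intertwining the actions of $M_d(\bbC)\otimes\cA(I_+)$. By Haag duality it has the form $(\eta_{ij})\mapsto(\sum_jw_j\eta_{ij})_i$, with $w_j\in\cA(I_-)$ and $\sum w_jw_j^*\le1$. So $\Psi$ lies within $1/8$ of $d^{-1/2}(w_i\zeta)_i$.

Now apply $U(m_1)$ and $U(m_2)$. We find that $\psi$ lies within $1/8$ of two vectors
\[
\psi_1=d^{-1/2}(x_i\zeta_1)_i,\qquad\psi_2=d^{-1/2}(y_i\zeta_2)_i.
\]
Here $\zeta_1,\zeta_2$ are unit vectors, $x_i\in\cA(I')$, $y_i\in\cA((-\alpha,\pi))$, and both $\sum x_ix_i^*$ and $\sum y_iy_i^*$ are at most $1$. For $s\ge2\alpha$, the operators $y_i(s)=e^{isP}y_ie^{-isP}$ commute with the $x_i^*$, by \eqref{eq:flow}. The Cauchy--Schwarz inequality gives
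\[
|\ip{\psi_1,e^{isP}\psi_2}|=\frac1d\Big|\sum_i\ip{y_i(s)^*\zeta_1,\,x_i^*e^{isP}\zeta_2}\Big|\le\frac1d.
\]
Lemma \ref{lem:hardy} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Apply Proposition \ref{prop:vector} to the Virasoro module generated by a lowest weight vector of $\pi$. By hypothesis, $\Psi_j^+$ lies within $\delta$ of the sum of the vacuum subrepresentations of $\pi\boxtimes\bar\pi$. That sum is therefore non-zero. By Longo's theorem \cite[Thm.~4.1]{Lon90}, in the form recalled in \cite[\S4.4]{Ten24}, $\pi$ has finite index $d^2$. The vacuum then occurs exactly once.

For an interval $\tilde I$, put $M(\tilde I)=\pi(\cA(\tilde I'))'$. The subfactor $\pi(\cA(\tilde I))\subset M(\tilde I)$ is irreducible, and its unique normal conditional expectation $E_{\tilde I}$ is given by the standard left inverse of $\pi$ \cite{GL96}. In particular these expectations are covariant and compatible with inclusions of intervals. Call an isometry $R:\cH\to\cH_\pi$ \emph{adapted} to $\tilde I$ if
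\begin{enumerate}
\item[(a)] $Rx=\pi(x)R$ for $x\in\cA(\tilde I)$;
\item[(b)] $R^*yR\in\cA(\tilde I)$ and $\pi(R^*yR)=E_{\tilde I}(y)$ for $y\in M(\tilde I)$;
\item[(c)] $E_{\tilde I'}(RR^*)\le d^{-2}$.
\end{enumerate}
This notion is covariant under diffeomorphisms.

In the model of Section \ref{sec:standard}, let $R$ be an isometric intertwiner from the vacuum to $\rho\bar\rho$. We claim that $R$ is adapted to $I_+$. Property (a) is clear. If $y\in M(I_+)=\cA(I_+)$, then $y$ commutes with $\bar\rho(\cA(I_-))$, so $R^*yR\in\cA(I_+)$. Hence $\rho(R^*\,\cdot\,R)$ is a normal conditional expectation, which gives (b). Thus $RR^*$ is the Jones projection of $E_{I_+}$ on the cyclic subspace of $R\Omega$. The dual expectation sends the Jones projection to the inverse of the index \cite{Kos86}, which gives (c).

We have $\Psi_j=w\Psi_j^+$ for a partial isometry $w\in\cA(I_-)$, and $\Psi_j^+$ is within $\delta$ of the range of $R$. Applying $U_\pi(m_j)$, we see that $\psi$ is within $\delta$ of vectors
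\[
\psi_1=\pi(x)R_1\zeta_1,\qquad\psi_2=\pi(y)R_2\zeta_2.
\]
Here $x,y,\zeta_1,\zeta_2$ have norm at most $1$, with $x\in\cA(I')$ and $y\in\cA((-\alpha,\pi))$. The isometries $R_1$ and $R_2$ are adapted to $I$ and $(-\pi,-\alpha)$, respectively.

By covariance, $e^{isP}\psi_2=\pi(y_s)R_{2,s}\zeta_{2,s}$, where $y_s\in\cA(I_s)$ and $R_{2,s}$ is adapted to $I_s'$. Let $s\ge2\alpha$. Locality, \eqref{eq:flow} and (a) give
\[
R_1^*\pi(x^*)\pi(y_s)R_{2,s}=y_s\,R_1^*R_{2,s}\,x^*.
\]
Since $R_{2,s}R_{2,s}^*\in M(I_s)\subset M(I)$, properties (b) and (c) give
\[
\norm{R_1^*R_{2,s}}^2=\norm{E_I(R_{2,s}R_{2,s}^*)}=\norm{E_{I_s}(R_{2,s}R_{2,s}^*)}\le d^{-2}.
\]
Hence $|\ip{\psi_1,e^{isP}\psi_2}|\le1/d$, and Lemma \ref{lem:hardy} applies.
\end{proof}

\subsection{Light sectors}\label{sec:light}

The remaining values $h<C_0c$ in Theorem \ref{thm:B} form a finite set, so it is enough to bound the number of states of each fixed weight. We do this by tracking the dependence on the net in the proof of the split property by Morinelli, Tanimoto and Weiner \cite{MTW18}, and then averaging over rotations. The split property is used for related estimates, for a single theory, in \cite{HT26,WY26}.

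We identify $\overline{\cV(I)\Omega}$ with $L(c,0)$. An operator or vector is called \emph{universal} if it is built from $T$ and $\Omega$ by a formula which does not depend on $\cA$. Universal operators and their adjoints preserve $L(c,0)$. The input we need is \cite[Prop.~3.1]{MTW18}: if two open intervals $I_a,I_b$ cover the circle and $0<r<1$, then
\begin{equation}\label{eq:MTW}
r^{L_0}=X_aX_b\qquad\text{with }X_a\in\cV(I_a),\ X_b\in\cV(I_b).
\end{equation}
The factors constructed there are explicit products of exponentials of the stress-energy tensor, so they are universal.

Fix $\mathsf I_1=(-7\pi/16,7\pi/16)$ and $\mathsf I_2=\mathsf I_1+\pi$. Put $N=\cA(\mathsf I_1)\vee\cA(\mathsf I_2)$, and let $\varphi_0$ be the normal product state $xy\mapsto\omega(x)\omega(y)$ on $N$. The next lemma follows the strategy of \cite{MTW18}.

\begin{Lemma}\label{lem:ring}
There are $r\in(0,1)$ and piecewise continuous families of universal vectors $\xi_z,\eta_z\in L(c,0)$, indexed by $|z|=r$, such that
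\[
\ip{\Omega,xz^{L_0}y\Omega}=\ip{\xi_z,xy\,\eta_z}\qquad(x\in\cA(\mathsf I_1),\ y\in\cA(\mathsf I_2)).
\]
\end{Lemma}

\begin{proof}
In this proof we view $S^1$ as the boundary of the unit disc. Put $\delta_z(w)=zw$ and $g_b(w)=(w+b)/(1+\bar bw)$. A complex M\"obius map $n$ sending the closed disc into the open disc can be written $n=g\delta_rg'$, with $g,g'$ automorphisms of the disc and $0<r<1$. The operators $U(n)=U(g)r^{L_0}U(g')$ represent the semigroup of such maps \cite{Ols81}. Put $\mathsf s(n)=gg'$.

Suppose that an interval $\tilde I$ contains the closure of $\mathsf s(n)I_*$, for some interval $I_*$. Applying \eqref{eq:MTW} to $g^{-1}\tilde I$ and the complement of $g'I_*$, we obtain
\begin{equation}\label{eq:move}
U(n)\,y=X\cdot U(\mathsf s(n))\,y\,U(\mathsf s(n))^*\cdot Y\qquad(y\in\cA(I_*)),
\end{equation}
where $X$ and $Y$ are bounded and universal, and $X\in\cV(\tilde I)$.

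Let $I_*$ be an interval shorter than $\pi$ which contains the closure of $\mathsf I_2$ and has positive distance from $\mathsf I_1$. Fix an angle $t_0$. There is a point $e\in S^1$ outside the closure of $\mathsf I_1$ such that $-e$ is outside the closure of $e^{it_0}I_*$. Let $n_2=g_{-ae/2}\,\delta_{1/2}\,g_{ae}$ with $0<a<1$. It fixes $0$ and has positive derivative there. As $a\to1$, the map $\mathsf s(n_2)$ tends to the constant $e$ locally uniformly away from $-e$. Fix $a$ so that $\mathsf s(n_2)(e^{it_0}I_*)$ has positive distance from $\mathsf I_1$.

The map $n_1=n_2^{-1}\delta_z$ has the form $w\mapsto kzw/(1+k'zw)$, with constants $k>0$ and $k'$. For small $z$ it sends the closed disc into the open disc. Write $n_1=g_b\delta_\zeta g_{b'}$, where $b=O(|z|^2)$ is the hyperbolic centre of the image. Then $b'=-n_1^{-1}(b)=O(|z|)$ and $\arg\zeta=\arg z+O(|z|)$. So $\mathsf s(n_1)$ tends to the rotation by $t_0$ as $|z|\to0$ and $\arg z\to t_0$.

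For such $z$, apply \eqref{eq:move} to $n_1$ and then to $n_2$. We obtain $z^{L_0}y=X\,U(s)yU(s)^*\,Y$ for $y\in\cA(I_*)$, where $s=\mathsf s(n_2)\mathsf s(n_1)$, $X\in\cV(\mathsf I_1')$, and $sI_*$ has positive distance from $\mathsf I_1$. On $I_*$, the map $s$ agrees with a diffeomorphism supported in $\mathsf I_1'$. Absorbing its unitary into $X$ and $Y$ gives
\begin{equation}\label{eq:factor}
z^{L_0}y=X_z\,y\,Y_z\qquad(y\in\cA(I_*)),
\end{equation}
with $X_z\in\cV(\mathsf I_1')$ and $Y_z$ universal. By compactness in $t_0$, there is an $r$ for which \eqref{eq:factor} holds on the whole circle $|z|=r$.

Let $f$ be supported in $\mathsf I_1'$ and equal to $1$ on $I_*$. For small $t$, rotation by $t$ maps $\cA(\mathsf I_2)$ into $\cA(I_*)$ and is implemented there by $e^{itT(f)}$. So for $y\in\cA(\mathsf I_2)$, we may use $X_ze^{itT(f)}$ and $e^{-itT(f)}Y_ze^{itL_0}$ at the point $ze^{it}$. Finitely many such arcs cover the circle. Now take $\xi_z=X_z^*\Omega$ and $\eta_z=Y_z\Omega$.
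\end{proof}

\begin{Lemma}\label{lem:overlap}
There is $\delta_c>0$, depending only on $c$, such that $\varphi_0$ is represented by a unit vector $\eta\in\cH$ with $\ip{\Omega,\eta}\ge\delta_c$.
\end{Lemma}

\begin{proof}
The average of $z^{L_0}$ over $|z|=r$ is the projection onto $\bbC\Omega$. By Lemma \ref{lem:ring} and normality, $\varphi_0$ is the average of the functionals $\ip{\xi_z,\,\cdot\,\eta_z}$ on $N$. Let $A=\sup\norm{\xi_z}$.

Choose an interval $\mathsf I_3$ disjoint from $\mathsf I_1$ and $\mathsf I_2$. The set of vectors $\eta_z$ is relatively compact. By the Reeh--Schlieder theorem for the Virasoro net, each $\eta_z$ lies within $1/(4A)$ of a vector $b\Omega$, with $b\in\cV(\mathsf I_3)$ and $\norm b\le A'$. The constants $A$ and $A'$ depend only on $c$. Since $b$ commutes with $N$, every projection $q\in N$ satisfies
\[
\varphi_0(q)\le AA'\,\omega(q)^{1/2}+\tfrac14.
\]
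Hence there is $\delta_c\in(0,\frac12]$ such that $\omega(q)\le\delta_c$ implies $\varphi_0(q)\le\frac12$. It follows that
\[
\norm{\varphi_0-\omega|_N}=2\sup_q\big(\varphi_0(q)-\omega(q)\big)\le2-2\delta_c.
\]
The vacuum is cyclic and separating for $N$. Take $\eta$ in its cone, and apply \eqref{eq:araki}.
\end{proof}

\begin{Proposition}\label{prop:light}
For each $n\ge1$ there is a number $D(c,n)$ which bounds the dimension of the space of quasi-primary vectors of weight $n$ in every conformal net of central charge $c$.
\end{Proposition}

\begin{proof}
Let $\mathsf I_0=(-\pi/16,\pi/16)$ and $N_0=\cA(\mathsf I_0)\vee\cA(\mathsf I_0+\pi)$. If $t$ is within $3\pi/8$ of $0$ or $\pi$, then $e^{itL_0}\eta$ induces the product state $\varphi_0$ on $N_0$. These angles fill three quarters of the circle. For a projection $q\in N_0$, the function $\log\norm{qz^{L_0}\eta}$ is subharmonic and non-positive in the disc. Comparing its value at $0$ with its boundary values gives
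\[
\delta_c^2\,\omega(q)\le\varphi_0(q)^{3/4}.
\]
Let $X\in N_0$ be self-adjoint with $\varphi_0(X^2)=1$. By Chebyshev's inequality, $\omega(1_{|X|>s})\le\delta_c^{-2}s^{-3/2}$. Integrating in $s$ and rescaling, we get
\begin{equation}\label{eq:L2}
|\omega(X)|\le3\delta_c^{-2}\,\varphi_0(X^2)^{1/2}\qquad(X=X^*\in N_0).
\end{equation}

Suppose there are $d$ orthonormal quasi-primary vectors of weight $n$. Since $J$ commutes with $L_0$ and $L_1$, we may take them to be $J$-fixed. They generate orthogonal copies $\iota_i\cH^{(n)}$ of one irreducible representation $\cH^{(n)}$ of the M\"obius group extended by the reflection. By the Bisognano--Wichmann theorem, the closure of $\cA(\tilde I)_{sa}\Omega$ is determined by this group action. So it contains $\iota_i\mathcal K(\tilde I)$, where $\mathcal K(\tilde I)\subset\cH^{(n)}$ is a real subspace with dense complex span which does not depend on $\cA$.

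Fix unit vectors $k\in\mathcal K(\mathsf I_0)$ and $k'\in\mathcal K(\mathsf I_0+\pi)$ with $b_n=\ip{k,k'}\ne0$. Approximate $\iota_ik$ by $x_i\Omega$ and $\iota_ik'$ by $y_i\Omega$, with self-adjoint $x_i\in\cA(\mathsf I_0)$ and $y_i\in\cA(\mathsf I_0+\pi)$. For $X=\sum x_iy_i$ we have
\[
\omega(X)\to d\,b_n,\qquad\varphi_0(X^2)=\sum_{i,j}\omega(x_ix_j)\omega(y_iy_j)\to d.
\]
By \eqref{eq:L2}, $d\le9\,\delta_c^{-4}|b_n|^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The gap $h$ is a positive integer. If $h\ge C_0c$, Theorem \ref{thm:heavy} bounds the size of a multiplet by $e^{C_0c}$. Otherwise Proposition \ref{prop:light} bounds it by $\max_{n<C_0c}D(c,n)$, because a multiplet consists of primary vectors. Undoing the reduction at the start of this section, we obtain a number $K(c)$ which bounds the size of every multiplet at central charge at most $c$.
\end{proof}

\section{Applications and outlook}\label{sec:applications}

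\subsection{Symmetry groups and primary fields}

An automorphism of a conformal net is a unitary which fixes $\Omega$ and normalizes each local algebra. It commutes with the Virasoro action \cite[\S3.3]{CKLW18}.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\cB=\cA^G$. Then $\cH_\cB$ is the space of $G$-fixed vectors, so the eigenspace in the statement has weight equal to the gap. An orthonormal basis of a non-trivial irreducible subrepresentation of this eigenspace satisfies \eqref{eq:multiplet}, by Schur's lemma. It is therefore a multiplet, and has at most $K(c)$ elements.

Now let $G$ be finite. Its image in one such irreducible representation is a non-trivial finite subgroup of $U(d)$ with $d\le K(c)$. By Jordan's theorem on finite linear groups, the non-abelian composition factors of this image have order bounded in terms of $c$. The kernel is a smaller group of automorphisms of the same net, and we conclude by induction on $|G|$.
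\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Take $\cB=\cV$. If there is a primary vector of positive weight, the least such weight is the gap. Orthonormal primary vectors of that weight generate orthogonal isomorphic Virasoro modules, so they form a multiplet.
\end{proof}

Every simple unitary vertex operator algebra is strongly local \cite[Thm.~1.1]{WY26}. It therefore generates a conformal net with the same Virasoro action and the same unitary automorphisms \cite[\S6]{CKLW18}. So Theorem \ref{thm:A} and Corollary \ref{cor:C} also hold for simple unitary vertex operator algebras and groups of unitary automorphisms.

The next consequence concerns the realization of tensor categories by conformal nets. It holds however large the ambient category is allowed to be.

\begin{Corollary}
For each $c$, there are only finitely many non-abelian finite simple groups $S$ such that $\Rep(S)$ is a full braided subcategory of the representation category of a conformal net of central charge at most $c$.
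\end{Corollary}

\begin{proof}
The algebra of functions on $S$ is a connected commutative Q-system in $\Rep(S)$. It defines a local extension of the net on which $S$ acts faithfully \cite{LR95}. This extension is a conformal net with the same central charge \cite{Car04}, so Theorem \ref{thm:A} applies.
\end{proof}

\begin{Remark}
In Theorem \ref{thm:B}, multiplicity cannot be replaced by the dimension of the lowest eigenspace of $\cH\ominus\cH_\cB$. For $k$ divisible by $4$, the simple current extension of the $SU(2)$ WZW net at level $k$ has $c<3$ and gap $k/4$, and that eigenspace has dimension $k+1$. This example also shows that the gap is not bounded in terms of $c$.
\end{Remark}

\subsection{Outlook}

Theorem \ref{thm:A} does not restrict solvable groups, nor the number of composition factors. We expect the full analogue of Jordan's theorem to hold.

\begin{Conjecture}
Every finite group of automorphisms of a conformal net of central charge at most $c$ has an abelian subgroup whose index is bounded in terms of $c$.
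\end{Conjecture}

The first case beyond our method is $\bbZ/p\rtimes\bbZ/\ell$ with $p$ and $\ell$ large. There the lightest charged fields may see only the quotient $\bbZ/\ell$. The lightest fields charged under $\bbZ/p$ then lie in inequivalent sectors of the $\bbZ/p$-fixed subnet, and do not form a multiplet. One would need to bound the number of distinct lightest sectors as well as their multiplicities.

A second question is whether, for rational nets, the condition $h\ge C_0(c+1)$ can be dropped from Theorem \ref{thm:D} at the price of a larger bound. Section \ref{sec:light} handles small weights only for fields which are local. A positive answer would show that the central charge of a rational net bounds the Jones index of its lightest non-trivial sector.

\end{document}
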